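\documentclass[oneside,a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{theorem}
\newcommand{\injrad}{\operatorname{injrad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Four-manifolds with curvature bounded above]{On diffeomorphism types of four-manifolds with curvature bounded above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger's finiteness theorem rests on Klingenberg's estimate of the injectivity radius, and it assumes a two-sided curvature bound. Once the injectivity radius is bounded below, the lower curvature bound is known to be superfluous, except in dimension four, where only finiteness up to homeomorphism was available. We settle this remaining case: closed four-manifolds with $\sec\le K$, $\injrad\ge i$ and $\vol\le V$ fall into finitely many diffeomorphism types. In fact, two such manifolds are diffeomorphic as soon as they are close in the Gromov--Hausdorff distance. The main tool is a gluing theorem for $C^0$-small smooth embeddings that holds in every dimension.
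\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold with distance function $d$. We write $B(p,r)$, $\bar B(p,r)$ and $S(p,r)$ for the open ball, the closed ball and the sphere of radius $r$ at $p$, and $d_p=d(p,\cdot)$. The length of a shortest closed geodesic of $M$ is denoted by $\ell(M)$. A map $\varphi:M\to M'$ is an {\it $\eps$-approximation} if it changes distances by at most $\eps$ and has $\eps$-dense image. Klingenberg's lemma on the nearest cut point gives the following estimate.

\begin{lemma}[Klingenberg \cite{Kl}]\label{lem:Kl}
If $\sec\le K$ with $K>0$, then
$\injrad(M)\ge\min\{\pi/\sqrt K,\ \ell(M)/2\}$.
\end{lemma}

Cheeger \cite{Ch} combined this with a lower bound for $\ell(M)$ to prove that bounds on $|\sec|$, diameter and volume leave only finitely many diffeomorphism types (see also \cite{Peters}). Xu \cite{Xu} sharpened Klingenberg's lemma, and used it to replace the upper curvature bound in Cheeger's theorem by a lower bound on the essential conjugate radius. His argument depends on the lower curvature bound. So does the theorem of Anderson and Cheeger \cite{AC} for Ricci curvature, and so does the four-dimensional finiteness theorem of Pro and Wilhelm \cite{PW}, which assumes only $\sec\ge k$, a lower volume bound and an upper diameter bound.

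Here we keep the hypotheses of Lemma~\ref{lem:Kl} and assume no lower curvature bound of any kind. Let $\M^n(K,i,V)$ be the class of closed connected Riemannian $n$-manifolds with
$$\sec\le K,\qquad \injrad\ge i>0,\qquad \vol\le V.$$
It is precompact in the Gromov--Hausdorff topology, but its limits are singular and their geodesics may branch. The following is known.

\begin{theorem}[Grove--Petersen--Wu \cite{GPW}, Lytchak--Nagano \cite{LN}]\label{thm:known}
In a convergent sequence from $\M^n(K,i,V)$, all but finitely many manifolds are homeomorphic to the limit. The class $\M^n(K,i,V)$ contains finitely many homeomorphism types and, if $n\neq4$, finitely many diffeomorphism types.
\end{theorem}

The last assertion uses the fact that a closed topological manifold of dimension $n\ne4$ has finitely many smoothings. In dimension four this fails already for the K3 surface \cite{FS}, and to our knowledge the case $n=4$ has remained open. We prove it in the following strong form.

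\begin{thma}[Smooth stability]
Given $K,i,V$ and $\eta>0$, there is $\eps>0$ with the following property. If $M,M'\in\M^4(K,i,V)$ and $\varphi:M\to M'$ is an $\eps$-approximation, then there is a diffeomorphism $f:M\to M'$ such that $d(f(x),\varphi(x))<\eta$ for all $x\in M$.
\end{thma}

\begin{thmb}[Finiteness without a lower curvature bound]
The class $\M^4(K,i,V)$ contains only finitely many diffeomorphism types. Consequently, for every $n$ and all $K,V,\ell_0>0$, the closed connected $n$-manifolds with $\sec\le K$, $\vol\le V$ and no closed geodesic shorter than $\ell_0$ have finitely many diffeomorphism types.
\end{thmb}

Neither the volume bound nor the bound on closed geodesics can be omitted, as rescaled products of hyperbolic surfaces show. Theorem~B implies that along any sequence of distinct smoothings of one closed four-manifold, metrics with $\sec\le1$ and $\injrad\ge1$ must have volume tending to infinity. After rescaling to $\ell(M)=1$, it also gives the next statement.

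\begin{theorem}
For every $C>0$, there are only finitely many diffeomorphism types of closed connected four-manifolds with $\sec\le0$ and $\vol(M)\le C\,\ell(M)^4$.
\end{theorem}

Theorem~A shows that a singular limit remembers the smooth structure of the manifolds that converge to it.

\begin{theorem}
If two sequences $M_k$ and $M'_k$ in $\M^4(K,i,V)$ have isometric Gromov--Hausdorff limits, then $M_k$ is diffeomorphic to $M'_l$ for all large $k$ and $l$.
\end{theorem}

The obstacle in dimension four is that diffeomorphisms which are only $C^0$-close cannot in general be patched together. We show that they can be patched if they are given as a family. For a map $f$ between subsets of a metric space, we call $|f|=\sup_y d(y,f(y))$ the {\it size} of $f$.

\begin{theorem}[Gluing theorem]\label{thm:glue}
For every integer $m\ge1$ there are $\eps_0,C>0$ with the following property. Let $M,M'$ be closed connected Riemannian $n$-manifolds, isometrically embedded as metric spaces in a common metric space. Assume that $\injrad(M)\ge2$ and that
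\begin{enumerate}
\item[$(\ref{thm:glue}.1)$] for $0<\rho\le\frac1{20}$, no ball of radius $5\rho$ in $M$ contains more than $m$ points with mutual distances $\ge\rho/2$.
\end{enumerate}
Let $f_x:\bar B(x,1)\to M'$, $x\in M$, be smooth embeddings of size $\le\eps\le\eps_0$, such that $f_x(y)$ is smooth in $(x,y)$. Then there is a diffeomorphism $M\to M'$ of size $\le C\eps$.
\end{theorem}

Let us describe how Theorem~A is proved. Suppose that $M$ and $M'$ are close to a limit space $X$. The unit spheres of $X$ turn out to be topological $3$-manifolds. In dimension three, homeomorphisms can be smoothed with parameters, thanks to Hatcher's proof of the Smale conjecture \cite{Ha}. We therefore obtain small diffeomorphisms from the unit spheres of $M$ to those of $M'$, depending smoothly on the centre. Coning them off along geodesics gives the embeddings $f_x$ of Theorem~\ref{thm:glue}.

To glue the $f_x$, one has to cut off a $C^0$-small smooth isotopy across a distance sphere while keeping it $C^0$-small. Multiplying its vector field by a bump function does not achieve this, since points may then drift far along the sphere. Instead we extend the isotopy periodically to an infinite cylinder, turn it off there very slowly, and compress the cylinder back into a thin shell.

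The periodic extension is the wrapping device of \v Cernavski\u\i\ \cite{Ce} and Edwards--Kirby \cite{EK}, and the gluing follows the pattern of Siebenmann's topological theory \cite{Si}. That distance spheres are manifolds was proved for $\CAT(0)$ four-manifolds by Lytchak, Nagano and Stadler \cite{LNS}. We give a direct proof for our limits, using the principle from \cite{LN} that the distance to a point is well behaved in a punctured neighbourhood of it.

For $n\ge5$, the finiteness theorem of \cite{GPW} needs no curvature bound at all. We do not prove this for $n=4$: the upper bound is used in an essential way in Lemma~\ref{lem:angle}.

Theorem~\ref{thm:glue} is proved in Section~2, and Theorems~A and~B in Section~3.

\section{Proof of the gluing theorem}

We begin with the cut-off construction.

\begin{lemma}\label{lem:cut}
There is an absolute constant $C_0\ge50$ with the following property. Let $p$ be a point of a Riemannian manifold $M$, let $0<100\eps\le\rho$, and assume $\injrad(p)\ge3\rho$. Let $\Lambda$ be a compact manifold, possibly with boundary, and let
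$$g_{\lambda,t}:\bar B(p,2\rho)\to M,\qquad (\lambda,t)\in\Lambda\times[0,1],$$
be a smooth family of embeddings of size $\le\eps$, with $g_{\lambda,0}$ the inclusion. Then there is a smooth family $G_\lambda$ of diffeomorphisms of $M$ such that
\begin{enumerate}
\item[$(\ref{lem:cut}.1)$] $G_\lambda=g_{\lambda,1}$ on $B(p,\rho)$, and $G_\lambda$ is the identity outside $B(p,\frac32\rho)$;
\item[$(\ref{lem:cut}.2)$] $|G_\lambda|\le C_0\eps$;
\item[$(\ref{lem:cut}.3)$] $G_\lambda(y)=y$ whenever, for all $t$, the map $g_{\lambda,t}$ fixes every point of its domain in $B(y,C_0\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $W=T_pM$ let $r(w)=(|w|-\rho)/\eps$, and put $W_a=\{r\le a\}$. We identify $W_{50}$ with $\bar B(p,\rho+50\eps)$ by $\exp_p$. Write $g$ for the restriction of $g_{\lambda,t}$ to $W_{40}$. Then $|r\circ g-r|\le1$. A point with $r<a-1$ never lies on $g(\partial W_a)$ during the isotopy, so
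$$W_{a-1}\subset g(W_a)\qquad(1\le a\le40).$$
An increasing diffeomorphism of $\mathbb R$ that is the identity on $(-\infty,0]$ acts on $W$ by changing $r$ and preserving directions. We call such maps {\it radial}.

We first extend $g$ to $W$. Fix radial maps $s_1,s_2$ with $r\le s_j(r)\le r+3$ such that
\begin{align*}
&s_1(r)=r\ \text{ for } r\notin(0,30), && s_1(r)=r+3\ \text{ for } 1\le r\le20,\\
&s_2(r)=r\ \text{ for } r\le10, && s_2(r)=r+3\ \text{ for } r\ge11.
\end{align*}
The map $gs_1g^{-1}$ is supported in $\{-1\le r\le31\}$, and we extend it by the identity to a diffeomorphism of $W$. Put
$$s=s_1s_2,\qquad T=(gs_1g^{-1})s_2,$$
and let $\tau$ be the translation $r\mapsto r+3$. Then $r+3\le s(r)\le r+6$ for $r\ge1$, and
\begin{enumerate}
\item[(a)] $Tg=gs$ on $W_9$;
\item[(b)] $r(Tw)\ge r(w)+1$ whenever $r(w)\ge2$;
\item[(c)] $T=s=\tau$ on $\{r\ge30\}$.
\end{enumerate}
Indeed, (a) holds because $s_2$ is the identity on $W_{10}\supset g(W_9)$, and (c) is immediate. For (b), use $r(Tw)\ge s_1(s_2(r)-1)-1$ with $r=r(w)$. If $2\le r\le11$, then $s_1$ adds $3$ at $s_2(r)-1\in[1,13]$. If $r\ge11$, then $s_2$ adds $3$ at $r$.

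Define
$$\hat g(w)=T^jgs^{-j}(w),\qquad\text{where $j\ge0$ is such that } s^{-j}(w)\in W_9 .$$
Such a $j$ exists, and by (a) the value does not depend on it. Thus $\hat g$ is an injective local diffeomorphism of $W$, it equals $g$ on $W_9$, and $\hat gs=T\hat g$. By (b), every backward orbit of $T$ reaches $W_8\subset g(W_9)$, so $\hat g$ is onto. The diffeomorphism $\hat g=\hat g_{\lambda,t}$ depends smoothly on $(\lambda,t)$, and $\hat g_{\lambda,0}$ is the identity.

Suppose $r(w)>9$ and take the least admissible $j$. Then $6<r(s^{-j}w)\le9$. By (b), the $T$-orbit of $gs^{-j}(w)$ enters $\{r\ge30\}$ after at most $25$ steps, and from then on $T$ is the radial map $\tau$. This has two consequences. First, if $r(w)\ge200$, then $j\ge25$ and $r(\hat gw)\ge30$. Hence
\begin{equation}
\hat g\tau=\tau\hat g\quad\text{on }\{r\ge200\}.\tag{\ref{lem:cut}.4}
\end{equation}
Second, for $w\ne0$ let $\bar w\in S(p,\rho)$ be the point in the direction of $w$. Radial maps do not change $\bar w$. An application of $g^{\pm1}$ within $\{0\le r\le41\}$ moves $\bar w$ by at most $83\eps$ in $M$, because $d(w,\bar w)\le41\eps$ there. At most $51$ such applications occur in $\hat g(w)$. So there is an absolute constant $C_1$ with
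\begin{equation}
d\big(\overline{\hat g(w)},\bar w\big)\le C_1\eps\quad\text{whenever } r(w)\ge8.\tag{\ref{lem:cut}.5}
\end{equation}

Next we turn the isotopy off. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $L\ge200$ put
$$h_\lambda(w)=\hat g_{\lambda,\chi(r(w)/L)}(w).$$
Regard $\{r\ge30\}$ as a product cylinder $S^{n-1}\times[30,\infty)$. By (\ref{lem:cut}.4) and compactness, $\partial_t\hat g$ and $(D\hat g)^{-1}$ are bounded on $\{r\ge200\}$, uniformly in $(\lambda,t)$. Since
$$Dh_\lambda=D\hat g+L^{-1}\chi'(r/L)\,\partial_t\hat g\otimes dr,$$
we can fix $L$ so large that every $h_\lambda$ is a local diffeomorphism of $W$. It is the identity outside $W_{2L}$, hence a covering of $W$, hence a diffeomorphism.

Finally, let $c$ be a radial map that is the identity on $W_9$ and satisfies $c(W_{2L})=W_{20}$. Put $G_\lambda=ch_\lambda c^{-1}$. It equals $g_{\lambda,1}$ on $W_8$ and is the identity outside $W_{20}$. We extend it by the identity to $M$, and (\ref{lem:cut}.1) follows. If $8<r(w)\le20$, then $7<r(G_\lambda w)\le20$, and (\ref{lem:cut}.5) gives $d(w,G_\lambda w)\le(C_1+40)\eps$. This proves (\ref{lem:cut}.2).

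In (\ref{lem:cut}.3) only the case $8<r(y)\le20$ needs comment. There $g$ fixes the part $0\le r\le40$ of the ray through $y$, for all $t$. So $T=s$ on the part $r\ge2$ of this ray, and $\hat g$ fixes the part $r\ge8$ pointwise. The same is then true of $h_\lambda$ and $G_\lambda$.
\end{proof}

The number $L$ depends on the derivatives of the isotopy, over which we have no control. It does not enter (\ref{lem:cut}.2), because the compression $c$ is radial.

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Put $\rho=1/(20m)$, and choose a maximal set $P\subset M$ of points with mutual distances $\ge\rho/2$. By (\ref{thm:glue}.1) we can split $P$ into subsets $P_1,\dots,P_m$, in each of which mutual distances are $\ge5\rho$. For $0\le j\le m$ put
$$R_j=1-10j\rho,\qquad \rho_j=\Big(1-\frac j{4m}\Big)\rho,\qquad \eps_j=(1+2C_0)^j\eps,$$
and let $U_j$ be the union of the balls $B(p,\rho_j)$ with $p\in P_1\cup\dots\cup P_j$. Then $R_m=\frac12$, $U_0=\emptyset$ and $U_m=M$. Choose $\eps_0$ so small that $200C_0\eps_m\le\rho/m$.

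We construct inductively smooth families of embeddings $f^j_x:\bar B(x,R_j)\to M'$ of size $\le\eps_j$, such that for $y\in U_j$ the point $f^j_x(y)$ does not depend on $x\in\bar B(y,R_j)$. We start with $f^0_x=f_x$.

Assume that $f^j$ is given, and let $p\in P_{j+1}$. For $x\in\Lambda=\bar B(p,R_j-4\rho)$ let $x_t$, $0\le t\le1$, be the minimal geodesic from $x$ to $p$. All the maps $f^j_{x_t}$ are defined on $\bar B(p,4\rho)$. For $y\in\bar B(p,2\rho)$, the path $t\mapsto f^j_{x_t}(y)$ starts in $f^j_x(B(p,3\rho))$ and stays within $\eps_j$ of $y$. As $2\eps_j<\rho$, it cannot meet the frontier $f^j_x(S(p,3\rho))$ of that set. Therefore
$$g_{x,t}=(f^j_x)^{-1}\circ f^j_{x_t}:\bar B(p,2\rho)\to M$$
is a well-defined smooth family of embeddings of size $\le2\eps_j$, and $g_{x,0}$ is the inclusion. Let $G_{p,x}$ be the diffeomorphisms given by Lemma~\ref{lem:cut}. For $d(x,y)\le R_{j+1}$ define
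$$f^{j+1}_x(y)=\begin{cases}
f^j_x(G_{p,x}(y))&\text{if } y\in B(p,2\rho)\text{ for some } p\in P_{j+1},\\
f^j_x(y)&\text{otherwise}.\end{cases}$$
In the first case $p$ is unique and $x$ is interior to $\Lambda$. By (\ref{lem:cut}.1), the family is smooth. Each $f^{j+1}_x$ is a restriction of $f^j_x$ composed with disjointly supported diffeomorphisms of $\bar B(x,R_j)$. So it is an embedding, and its size is at most $\eps_j+2C_0\eps_j=\eps_{j+1}$.

Let $y\in U_{j+1}$. If $y\in B(p,\rho)$ with $p\in P_{j+1}$, then $f^{j+1}_x(y)=f^j_p(y)$, which does not depend on $x$. Otherwise $B(y,2C_0\eps_j)\subset U_j$, because $2C_0\eps_j\le\rho_j-\rho_{j+1}$. By the induction hypothesis, every $g_{x,t}$ fixes the points of its domain in this ball. Hence $f^{j+1}_x(y)=f^j_x(y)$ by (\ref{lem:cut}.3), and again there is no dependence on $x$. This completes the induction.

The map $f(y)=f^m_y(y)$ agrees with $f^m_x$ on $\bar B(x,\frac12)$ for every $x$. So it is a local diffeomorphism of size $\le\eps_m$. If $f(y)=f(y')$, then $d(y,y')\le2\eps_m<\frac12$, and hence $y=y'$. As $M$ is closed and $M'$ is connected, $f$ is a diffeomorphism.
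\end{proof}

\section{Proof of the smooth stability theorem}

After rescaling, we work in the class $\M=\M^4(\frac1{100},40,V)$. For $M\in\M$, balls of radius $\le10$ are convex $\CAT(\frac1{100})$ spaces; see \cite[Part~II]{BH} for this and the other facts on such spaces used below. In particular, $d_p$ is convex along geodesics in $B(p,10)$. Also, geodesics $\alpha,\beta:[0,1]\to\bar B(x,1)$ of constant speed starting at $x$ satisfy
$$d(\alpha(t),\beta(t))\le2t\,d(\alpha(1),\beta(1)).$$

By G\"unther's inequality, balls of radius $r\le1$ have volume at least a constant times $r^4$. So $\M$ is precompact, and a subset of $M$ with mutual distances $\ge\frac1{20}$ has at most $m=m(V)$ points. Expand a ball $B(x,5\rho)$ radially by the factor $1/(5\rho)$. By the last display, points at distance $\ge\rho/2$ go to points at distance $\ge\frac1{20}$. Thus every $M\in\M$ satisfies (\ref{thm:glue}.1) with the same $m$.

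We argue with sequences. Let $M_k,M'_k\in\M$, and let $\varphi_k:M_k\to M'_k$ be $\frac1k$-approximations. Passing to a subsequence, we may place all these manifolds in one compact metric space $Z$, so that $M_k$ and $M'_k$ converge in the Hausdorff sense to the same $X\subset Z$, and $|\varphi_k|\to0$. Balls of radius $\le10$ in $X$ are again convex $\CAT(\frac1{100})$ spaces. Hence geodesics of length $<10$ in $X$ are determined by their endpoints. We may assume that $\varphi_k$ is smooth: keep its values on the vertices of a fine triangulation, extend over the simplices by geodesic cones, and approximate.

We call subsets $N_k\subset Z$ {\it uniformly locally contractible} if there are $A,t_0>0$ such that, for $t<t_0$ and all large $k$, every ball of radius $t$ in $N_k$ contracts in the concentric ball of radius $At$. Here and below, subsets carry the restricted metric of $Z$. The first lemma collects known results.

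\begin{lemma}\label{lem:top}
Let $n\in\{2,3\}$, and let $N_k\subset Z$ be uniformly locally contractible topological $n$-spheres converging to a compact set $N$.
\begin{enumerate}
\item[$(\ref{lem:top}.1)$] If $n=2$, then $N$ is a topological $2$-sphere.
\item[$(\ref{lem:top}.2)$] If $N$ is a topological $n$-manifold, then for large $k$ there are homeomorphisms $N_k\to N$ whose size tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniform local contractibility implies that the convergence is $1$-regular in the sense of Whyburn. A $1$-regular limit of $2$-spheres is a $2$-sphere or a point \cite{Wh} (see also \cite{Be}). It is not a point here, since $N_k$ is not contractible.

For (\ref{lem:top}.2), extension over skeleta gives maps $a_k:N_k\to N$ and $b_k:N\to N_k$ of size tending to $0$. It also gives homotopies from $a_kb_k$ and $b_ka_k$ to the identities, whose tracks have diameter tending to $0$ \cite{Pe}. In particular $N$ is a homotopy sphere, hence a sphere by the Poincar\'e conjecture \cite{MT}. Now apply the $\alpha$-approximation theorem in dimensions two and three \cite{J2,J3}. It states that for each $\alpha>0$ there is $\beta>0$, depending on $N$, such that a homotopy equivalence from an $n$-sphere to $N$ is $\alpha$-close to a homeomorphism, provided that the tracks of the two homotopies, measured in $N$, have diameter $<\beta$.
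\end{proof}

Let $p\in X$, and let $p_k\in M_k$ converge to $p$. Put $S=S(p,1)\subset X$ and $S_k=S(p_k,1)\subset M_k$. Radial projection from $p_k$ to $S_k$ moves a point $w$ by $|d(p_k,w)-1|$. It follows that $S_k\to S$. Moreover, for $z\in S_k$ and $t<\frac12$, we can contract $B(z,t)$ along geodesics to $z$ and then project. This shows that
\begin{equation}
S_k\cap B(z,t)\ \text{ contracts in }\ S_k\cap B(z,2t).\tag{$*$}
\end{equation}

The next lemma says that small spheres centred on $S_k$ cross $S_k$ at a definite angle.

\begin{lemma}\label{lem:angle}
For each $y\in S$ there is $s_0\in(0,\frac14)$ with the following property. Let $y_k\in S_k$ converge to $y$, and let $0<s_1<s_0$. Then, for all large $k$,
$$|\langle\nabla d_{p_k},\nabla d_{y_k}\rangle|\le\tfrac12\quad\text{on }\ \{z\in S_k\,|\ s_1\le d(y_k,z)\le s_0\}.$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the compact space of unit speed geodesics $\gamma:[0,1]\to X$ starting at $y$. Put
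$$\theta_t(\gamma)=\frac{d(p,\gamma(t))-1}{t}.$$
By convexity, $\theta_t$ is monotone in $t$. By the first variation formula, it decreases as $t\downarrow0$ to $-\cos\angle_y(\gamma,[yp])$. This limit is continuous in $\gamma$, because the vertex $y$ is fixed \cite[Chapter~II.3]{BH}. By Dini's theorem, there is $s_0\in(0,\frac14)$ such that $\theta_{2s}-\theta_s\le\frac18$ on $\Gamma$ for all $s\le s_0$.

Suppose that the assertion fails at points $z_k$ along a subsequence. Let $\gamma_k:[0,1]\to M_k$ be the unit speed geodesic from $y_k$ through $z_k=\gamma_k(t_k)$. We may assume that $\gamma_k\to\gamma\in\Gamma$ and $t_k\to s\in[s_1,s_0]$. Then $\theta_s(\gamma)=0$. The function $h_k(t)=d(p_k,\gamma_k(t))$ is convex, and $h_k(0)=h_k(t_k)=1$. Hence
$$0\le h_k'(t_k)\le\frac{h_k(2t_k)-1}{t_k}\longrightarrow2\theta_{2s}(\gamma)\le\frac14 .$$
Since $h_k'(t_k)=\langle\nabla d_{p_k},\nabla d_{y_k}\rangle(z_k)$, this is a contradiction.
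\end{proof}

\begin{lemma}\label{lem:sphere}
For every $p\in X$, the sphere $S=S(p,1)$ is a topological $3$-manifold.
\end{lemma}

\begin{proof}
Fix $y\in S$, and take $s_0$ and $y_k$ as in Lemma~\ref{lem:angle}. Let $u=d_y|_S$ and $u_k=d_{y_k}|_{S_k}$, with level sets $\Sigma(s)$ and $\Sigma_k(s)$.

The function $u_k$ has no critical point $z$ with $0<u_k(z)<1$. Otherwise the geodesic $[y_kz]$ would be normal to $S_k$ at $z$, and this would give $d(p_k,y_k)=1\pm u_k(z)$. Since $u_k^2$ has a nondegenerate minimum at $y_k$, every $\Sigma_k(s)$ with $0<s<1$ is a smooth $2$-sphere.

Fix $s_1\in(0,s_0)$. For large $k$, Lemma~\ref{lem:angle} shows that the gradient of $u_k$ on $S_k$ has norm at least $\frac12$ on $\{s_1\le u_k\le s_0\}$. Let $s,s'\in(s_1,s_0)$. The flow of $\nabla u_k/|\nabla u_k|^2$ retracts this region onto $\Sigma_k(s)$, moving each point $z$ by at most $2|u_k(z)-s|$. It also gives a diffeomorphism $\Sigma_k(s)\to\Sigma_k(s')$ of size $\le2|s-s'|$.

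Consequently $\Sigma_k(s)\to\Sigma(s)$. Composing the contraction in $(*)$ with the retraction, we see that small $t$-balls of $\Sigma_k(s)$ contract in $6t$-balls. By Lemma~\ref{lem:top}, $\Sigma(s)$ is a $2$-sphere, and there are homeomorphisms $\Sigma_k(s)\to\Sigma(s)$ of size tending to $0$. As $s_1$ was arbitrary, we conclude that for any distinct $s,s'\in(0,s_0)$ there is a homeomorphism $\Sigma(s)\to\Sigma(s')$ of size $\le3|s-s'|$.

Thus $u$ is a completely regular map over $(0,s_0)$, that is, nearby fibres are related by homeomorphisms of small size. A completely regular map from a compact metric space onto an interval, with $2$-spheres as fibres, is a trivial bundle \cite{DH}. Hence $\{0<u<s_0\}$ is homeomorphic to $S^2\times(0,s_0)$, with $u$ as the second coordinate. So the neighbourhood $\{u<s_0\}$ of $y$ is an open cone over $S^2$.
\end{proof}

For $x\in M_k$ and $x'\in M'_k$, let $H(x,x')$ be the space of homeomorphisms $S(x,1)\to S(x',1)$, with the uniform topology.

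\begin{lemma}\label{lem:unif}
For each $\eta>0$ there is $\delta(\eta)\in(0,\eta)$ such that the following hold for all large $k$ and all $x\in M_k$, $x'\in M'_k$ with $d(x,x')<\delta(\eta)$.
\begin{enumerate}
\item[$(\ref{lem:unif}.1)$] $H(x,x')$ contains an element of size $<\eta$.
\item[$(\ref{lem:unif}.2)$] For $1\le j\le4$, every continuous map $\partial D^j\to H(x,x')$ with values of size $<\delta(\eta)$ extends to a continuous map on $D^j$ with values of size $<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $x_k,x'_k$ along a subsequence, with $\delta\to0$ and $x_k,x'_k\to p\in X$. Let $S=S(p,1)$. By $(*)$, Lemma~\ref{lem:sphere} and (\ref{lem:top}.2), there are homeomorphisms $a_k:S(x_k,1)\to S$ and $b_k:S(x'_k,1)\to S$ of size tending to $0$. The map $h\mapsto b_kha_k^{-1}$ identifies $H(x_k,x'_k)$ with the homeomorphism group of the fixed closed manifold $S$, and it changes sizes by at most $|a_k|+|b_k|$. That group is locally contractible \cite{Ce,EK}. So both assertions hold for large $k$, which is a contradiction.
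\end{proof}

We also need the parametrized form of Moise's approximation theorem. It goes back to Cerf \cite{Cerf}, and depends on Hatcher's theorem that $O(4)\to\operatorname{Diff}(S^3)$ is a homotopy equivalence \cite{Ha}.

\begin{lemma}[Moise, Cerf, Hatcher]\label{lem:smooth}
Let $E,E'$ be smooth fibre bundles over a closed manifold $B$, whose fibres are closed $3$-manifolds. Every homeomorphism $h:E\to E'$ over the identity of $B$ is a uniform limit of diffeomorphisms over the identity of $B$.
\end{lemma}

\begin{proof}
We recall how this follows from smoothing theory. Let $N$ be the fibre of $E$ and let $P$ be a disc. A {\it family of smoothings} of $N$ over $P$ is a smooth structure on $P\times N$ for which the projection to $P$ is a submersion. Such families are the simplices of a space of smoothings. We use two facts, valid in every dimension other than four \cite[Essay~V, \S\S1--2]{KS}. Restriction of smoothings to the germ of a closed subset is a fibration. The space of smoothings that are prescribed near a closed subset is homotopy equivalent to the corresponding space of sections of a bundle, here with fibre $\mathrm{Top}(3)/O(3)$. This fibre is contractible by Hatcher's theorem \cite[Appendix]{Ha}.

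Let $A\subset P$ be a subpolyhedron, let $C,D\subset N$ be compact, and let $O$ be a neighbourhood of $D$. Suppose that a family $\Gamma$ is the product structure near $Y=(A\times N)\cup(P\times C)$. By the facts above, there is a family over $P\times[0,1]$ that joins $\Gamma$ to one which is the product structure near $Y\cup(P\times D)$. It can be taken constant in the last variable near $Y$ and outside a compact subset of $P\times O$. Integrating a lift of $\partial/\partial t$ realizes this change of structure by a fibre-preserving isotopy, supported in $P\times O$ and fixed near $Y$.

Take a fine handle decomposition of $N$. Apply the last step four times, letting $D$ be the union of the handles of index $0,1,2,3$ in turn, and $O$ a union of disjoint small neighbourhoods of these handles. The result is an arbitrarily small fibre-preserving isotopy, fixed near $A\times N$, from the identity to a diffeomorphism between the product structure and $\Gamma$.

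Now let $P$ run through slightly enlarged handles of $B$, let $A$ be the part of $P$ in the earlier handles, and let $\Gamma$ be the structure pulled back by $h$. Each time, damp the isotopy off near $\partial P$ and compose $h$ with its final map. After finitely many steps $h$ has become a diffeomorphism.
\end{proof}

\begin{lemma}\label{lem:family}
For large $k$ there are diffeomorphisms $\psi_x:S(x,1)\to S(\varphi_k(x),1)$, depending smoothly on $x\in M_k$, such that $\sup_x|\psi_x|\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The spheres $S(x,1)$ and $S(\varphi_k(x),1)$ are the fibres of two smooth bundles over $M_k$. By Lemma~\ref{lem:smooth}, it suffices to find, for given $\eta>0$ and all large $k$, a fibrewise homeomorphism of size $<\eta$.

Put $\eta_4=\eta$ and $\eta_{j-1}=\frac12\delta(\frac12\eta_j)$ for $j=4,\dots,1$. Take $k$ so large that $|\varphi_k|<\delta(\eta_0)$ and that Lemma~\ref{lem:unif} applies to $\eta_0$ and to each $\frac12\eta_j$. Choose a triangulation of $M_k$ so fine that both bundles have trivializations over each simplex which identify any two fibres by a map of size $<\frac14\eta_0$.

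Over the vertices choose homeomorphisms of size $<\eta_0$, using (\ref{lem:unif}.1). Suppose that homeomorphisms of size $<\eta_{j-1}$ are given over the boundary of a $j$-simplex. Transported to its barycentre, they have size $<2\eta_{j-1}=\delta(\frac12\eta_j)$. By (\ref{lem:unif}.2) they extend over the simplex with size $<\frac12\eta_j$. Transported back, they have size $<\eta_j$. The lemma follows by induction on $j$.
\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem~A]
If the theorem were false for some $\eta$, there would be $\frac1k$-approximations $\varphi_k:M_k\to M'_k$ in $\M$, none of which is $\eta$-close to a diffeomorphism. So it is enough to find, in the setting above, diffeomorphisms $M_k\to M'_k$ of size tending to $0$.

Write $x'=\varphi_k(x)$. By means of the exponential maps, regard the $\psi_x$ of Lemma~\ref{lem:family} as a diffeomorphism from the unit sphere of $T_xM_k$ to that of $T_{x'}M'_k$. Then $\psi$ is a section of a bundle over $M_k$ with fibre $\operatorname{Diff}(S^3)$. The linear isometries form a subbundle with fibre $O(4)$. By Hatcher's theorem, $\psi$ is homotopic to a section of this subbundle. Smoothing the homotopy, we get a smooth family of diffeomorphisms $\psi^t_x$, $t\ge0$, with $\psi_x^t=\psi_x$ for $t\ge1$, and with $\psi^t_x$ a linear isometry independent of $t$ for $t$ near $0$.

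For unit vectors $v\in T_xM_k$ and $0\le r\le1$, define
$$f_x(\exp_x(rv))=\exp_{x'}\big(r\,\psi_x^{kr}(v)\big).$$
In normal coordinates $f_x$ is linear near the origin. Hence the maps $f_x:\bar B(x,1)\to M'_k$ form a smooth family of embeddings.

We claim that $\sup_x|f_x|\to0$. For $r\le\frac1k$, the displacement is at most $\frac2k+|\varphi_k|$. For $r\ge\frac1k$, we are comparing points with the same parameter on the geodesics $r\mapsto\exp_x(rv)$ and $r\mapsto\exp_{x'}(r\psi_x(v))$. The distances between their initial points, and between their endpoints at $r=1$, tend to $0$ uniformly. If the claim failed, a subsequence of such pairs would converge to two distinct geodesics of length $1$ in $X$ with the same endpoints. This is impossible.

All $M_k$ satisfy (\ref{thm:glue}.1) with the same $m$. For large $k$, Theorem~\ref{thm:glue} therefore gives a diffeomorphism $M_k\to M'_k$ of size at most $C\sup_x|f_x|$, and this tends to $0$.
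\end{proof}

It remains to deduce the finiteness theorem.

\begin{proof}[Proof of Theorem~B]
By precompactness, an infinite sequence of pairwise non-diffeomorphic manifolds in $\M^4(K,i,V)$ would have a Cauchy subsequence. This contradicts Theorem~A. For the second assertion, Lemma~\ref{lem:Kl} places the manifolds in question in $\M^n(K,i,V)$ with $i=\min\{\pi/\sqrt K,\ell_0/2\}$. The case $n=4$ has just been proved, and the other dimensions are covered by Theorem~\ref{thm:known}.
\end{proof}

\end{document}
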